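\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\AA{{\mathbb A}}
\def\HH{{\mathcal H}}
\def\UU{{\mathcal U}}
\def\dist{{\rm dist}}
\def\df{{\rm def}}
\def\res{{\rm res}}
\def\Lip{{\rm Lip}}
\def\d{{\rm d}}
\def\e{{\rm e}}
\def\<{\langle}
\def\>{\rangle}

\title[Parabolic attractors and Lipschitz ODEs]{Attractors of parabolic equations are attractors of Lipschitz ODEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\AA$ be the global attractor of a semilinear parabolic equation with backward uniqueness, such as the two-dimensional Navier--Stokes equations. Without any spectral gap condition, we construct an ordinary differential equation in $\R^N$ that has a globally Lipschitz right-hand side and whose global attractor is exactly a copy of $\AA$, carrying the same flow. The conjugacy is the restriction of a Lipschitz map $J$ from $\R^N$ into the phase space. Every solution of the parabolic equation is tracked, at a prescribed exponential rate, by the image under $J$ of a solution of the ordinary differential equation.

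The proof rests on a family of sets of approximate trajectories that the flow contracts and that are convex at small scales, and on an almost affine embedding of these sets into a Euclidean space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The global attractors of many dissipative partial differential equations have finite dimension (see Temam, 1988, or Robinson, 2001). One would like to deduce that the long-time behaviour of such an equation is that of an ordinary differential equation. An inertial manifold (Foias et al., 1988; Zelik, 2013) provides all that one could ask for: a Lipschitz ODE whose global attractor is a copy of the original one and whose solutions track those of the PDE exponentially. But the classical construction needs large gaps in the spectrum of the linear part, and does not cover the two-dimensional Navier--Stokes equations.

There have been several attempts to obtain such an ODE without the manifold. Eden et al.\ (1994) found one that has a projection of the attractor as its global attractor, but its vector field is discontinuous and its solutions need not be unique. Pinto de Moura et al.\ (2011), following Robinson (1999), obtained uniqueness by assuming that $\AA-\AA$ has finite Assouad dimension and that the PDE is Lipschitz on $\AA$; their ODE has an attractor that is only close to the copy of $\AA$. Romanov (2000) characterised the attractors that have a bi-Lipschitz projection, and Eden et al.\ (2011) and Kostianko \& Zelik (2017) gave examples that have none. Robinson \& S\'anchez-Gabites (2013) therefore turned to the time $T$ map. They reproduced it by a homeomorphism of a Euclidean space, again with an attractor that is only close to the copy of $\AA$, and they left open both the exact realisation and the case of continuous time. Other reductions retain an infinite-dimensional phase space (Foias et al., 2012; Kalantarov et al., 2021).

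In this paper we solve both problems for semilinear parabolic equations, and we do so with a Lipschitz vector field. Given any $\gamma>0$, Theorem \ref{main} provides globally Lipschitz maps $V:\R^N\to\R^N$ and $J:\R^N\to H$, where $H$ is the phase space, such that
\begin{enumerate}
\item[(i)] $J$ conjugates the flow of $\dot y=V(y)$ on its \emph{entire} global attractor to the flow on $\AA$;
\item[(ii)] every solution $u$ of the PDE satisfies $\|u(t)-Jy(t)\|\le C\e^{-\gamma t}$ for some solution $y$ of the ODE; and
\item[(iii)] for every solution $y$ of the ODE, $Jy(t)$ solves the PDE up to an error of order $\e^{-\gamma t}$.
\end{enumerate}
This is consistent with the counterexamples above, because the inverse of the conjugacy is neither linear nor Lipschitz: the coordinates of a point of $\AA$ depend on its past.

The main difficulty is exactness. The set $\AA$ may attract arbitrarily slowly, so the errors that come from extending a vector field off its copy can create new invariant sets. We never estimate the distance to $\AA$. We attract instead to a family of sets $X_\delta$ of approximate trajectories. The flow carries $X_\delta$ into $X_{\e^{-at}\delta}$, and $X_\delta$ is almost convex at the scale $\delta$. Convexity makes the nearest point almost unique, so a Lipschitz vector field can move towards it.

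Several ingredients adapt known ideas. We record the past with a linear filter driven by a nonlinear observable, as in the observers of Kazantzis \& Kravaris (1998) and Andrieu \& Praly (2006). Our embedding is built from orthogonal increments on finer and finer scales, in the manner of Nash (1954), Assouad (1983), and Tao (2021). Covers by flow boxes of bounded multiplicity appear in Bartels et al.\ (2008), and the tracking argument is a form of quantised feedback (Brockett \& Liberzon, 2000). We also use the following embedding theorem (Foias \& Olson, 1996; Hunt \& Kaloshin, 1999; for Banach spaces see Margaris \& Robinson, 2018, Section 2).

\begin{theorem}[H\"older--Ma\~n\'e]\label{HM}
Let $\mathcal M$ be a compact subset of a real Banach space $\mathscr B$ with finite upper box-counting dimension. There are a bounded linear map $\Lambda:\mathscr B\to\R^K$ and constants $C,\theta>0$ such that $\|\nu-\tilde\nu\|\le C|\Lambda(\nu-\tilde\nu)|^\theta$ for all $\nu,\tilde\nu\in\mathcal M$.
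\end{theorem}

Section 2 describes the equations. In Section 3 we find finitely many variables that determine the past in a H\"older continuous way, and in Section 4 we use them to define the sets $X_\delta$. Section 5 embeds these sets into a Euclidean space, and Section 6 makes the embedding differentiable along the flow. In Section 7 we turn the copy of $\AA$ into a local attractor. Section 8 makes the attractor global, adds the tracking property, and proves the main theorem.

\section{Parabolic equations and their histories}

Let $H$ be a real separable Hilbert space, let $A$ be a positive self-adjoint operator on $H$ with compact inverse, and let $0\le\alpha<1$. We consider mild solutions of
\begin{equation}\label{PDE}
\dot u+Au=A^\alpha f(u),
\end{equation}
where $f:H\to H$ is bounded, globally Lipschitz, and of class $C^2$. This is the usual form of a dissipative equation once its nonlinearity has been truncated outside an absorbing ball. It generates a semigroup $S(\cdot)$ with a global attractor $\AA$, which is the union of the bounded complete solutions.

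A \emph{history} is a function $h:(-\infty,0]\to H$ of the form
$$
h(t)=\int_{-\infty}^tA^\alpha\e^{-A(t-s)}F(s)\,\d s,\qquad\|F\|_{L^\infty}\le1+\sup\|f\|.
$$
Its \emph{residual} is $\eta=F-f(h)$, so that $\dot h+Ah=A^\alpha(f(h)+\eta)$. Write $\UU$ for the set of histories and put $B=\{h(0):h\in\UU\}$. Every bounded solution on $(-\infty,0]$ is a history. Continuing a history by solving (\ref{PDE}), and then shifting time, produces another history, so $B$ is positively invariant.

Fix $0<\beta<1-\alpha$. We use the following standard facts (see Henry, 1981).
\begin{enumerate}
\item[(H1)] $\UU$ is convex, and is compact for locally uniform convergence. Hence $B$ is compact and convex, and $Df$ is Lipschitz on $B$. All histories satisfy $\|h(t)-h(s)\|\le C|t-s|^\beta$.
\item[(H2)] If $\dot v+Av=A^\alpha(M(t)v+G)$ on $[s,s+1]$ with $\|M(t)\|\le\Lip f$, then $\|v(t)\|\le C(\|v(s)\|+\|G\|_{L^\infty})$ there. If $G=0$ then $\|A^\beta v(s+1)\|\le C\|v(s)\|$.
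\item[(H3)] There is an $L\ge1$ such that $\|S(t)u-S(t)v\|\le C\e^{Lt}\|u-v\|$.
\item[(H4)] $S(n)B$ can be covered by $C^n$ balls of radius $C2^{-n}$ with centres in $B$.
\end{enumerate}
The last of these follows by iterating the smoothing estimate in (H2), as in Efendiev et al.\ (2000). For the rest of the paper we fix $\gamma>0$ and a number
$$
a>\max(2\gamma,\,56L/\beta^2).
$$

\section{Recording the past with finitely many variables}

Let $\mathscr B$ be the dual of the space of Lipschitz functions on $B$, the latter having the norm $\max(\sup|\psi|,\Lip\,\psi)$. Write $\<u\>\in\mathscr B$ for evaluation at $u\in B$, so that $\|\<u\>-\<v\>\|_{\mathscr B}\le\|u-v\|$. We first show that a solution is determined by its weighted occupation measure. No assumption on periodic orbits is needed.

\begin{lemma}\label{occupation}
Let $u,v:[-T,\infty)\to B$ be solutions such that
$$
\Big\|\int_{-T}^0\e^{at}\big(\<u(t)\>-\<v(t)\>\big)\,\d t\Big\|_{\mathscr B}\le C_*\e^{-aT}.
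$$
Then $\|u(-s)-v(-s)\|\le C\e^{-T}$ for $0\le s\le T/4$, where $C$ depends on $C_*$ but not on $u$, $v$, or $T$.
\end{lemma}

\begin{proof}
We may assume that $T$ is large. Put $\zeta=\e^{-aT}$.

For a unit vector $n\in H$ and $\sigma=\zeta^{1/2}$ define functions on $B$ by
$$
\psi_0(p)=\frac1\sigma\int_0^\sigma(S(t)p,n)\,\d t,\qquad\psi(p)=a\psi_0(p)+\frac{(S(\sigma)p-p,n)}\sigma.
$$
Along any solution $\frac{\d}{\d t}[\e^{at}\psi_0(u)]=\e^{at}\psi(u)$. The norm of $\psi$ is at most $C/\sigma$, so $|\psi_0(u(0))-\psi_0(v(0))|\le C\zeta/\sigma$. Since $|\psi_0(p)-(p,n)|\le C\sigma^\beta$,
\begin{equation}\label{attime0}
\|u(0)-v(0)\|\le C\zeta^{\beta/2}.
\end{equation}
With (H1) this proves the lemma for $s\le\epsilon:=\zeta^{1/4}$.

Now let $\epsilon\le s\le T/4$, and set $p=u(-s)$ and $q=v(-s)$. Consider the test function $\psi=\min(\epsilon,\dist(\cdot,v([-s,0])))$. If $\psi(u(-t))=\epsilon$ for all $t\in[s-\epsilon,T]$, then the integrals of $\e^{at}\psi(u(t))$ and $\e^{at}\psi(v(t))$ differ by at least $\epsilon^2\e^{-as}\ge\zeta^{3/4}$, contrary to the hypothesis. So $\|u(-t)-v(-t')\|<\epsilon$ for some $t\in[s-\epsilon,T]$ and $t'\in[0,s]$. If $t\ge s$ we apply $S(t-s)$, and otherwise we use (H1). In both cases we find a $\theta\in[0,T]$ with
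$$
\|p-S(\theta)q\|\le\rho:=C\e^{LT}\zeta^{\beta/4}.
$$
By symmetry $\|q-S(\theta')p\|\le\rho$ for some $\theta'\in[0,T]$.

Put $\tau=\theta+\theta'$. If $\tau\le\rho^{1/2}$ then $\|p-q\|\le\rho+C\rho^{\beta/2}$. Otherwise let $k$ be the least integer with $k\tau\ge s$, so that $k\tau\le3T$ and $k\le CT\rho^{-1/2}$. The map $S(\tau)$ moves $p$ and $q$ by at most $C\e^{LT}\rho$, so $S(k\tau)$ moves them by at most $CT\e^{4LT}\rho^{1/2}$. Also $\|S(k\tau)p-S(k\tau)q\|\le C\e^{3LT}\zeta^{\beta/2}$ by (\ref{attime0}). In either case
$$
\|p-q\|\le C\e^{6LT}\zeta^{\beta^2/8}\le C\e^{-T}.\qedhere
$$
\end{proof}

A \emph{chain} is a right-continuous function $w:(-\infty,0]\to B$ that solves (\ref{PDE}) apart from jumps at finitely many times $t_i\le0$. Its \emph{defect} is
$$
\df(w)=\sum_i\e^{at_i}\|w(t_i)-w(t_i^-)\|.
$$
Applying (H3) to each jump gives
\begin{equation}\label{shadow}
\|w(t)-S(t+T)w(-T)\|\le C\e^{(a+L)T}\df(w),\qquad-T\le t\le0.
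\end{equation}
We write $\|v\|_a=\sup_{t\le0}\e^{at}\|v(t)\|$.

\begin{proposition}\label{filter}
There are a Lipschitz map $\phi:B\to\R^K$ and a $b\in(0,1)$ such that the vectors $\Phi(w)=\int_{-\infty}^0\e^{at}\phi(w(t))\,\d t$ satisfy
$$
\|w-\tilde w\|_a\le C\big(|\Phi(w)-\Phi(\tilde w)|+\df(w)+\df(\tilde w)\big)^b
$$
for all chains $w$ and $\tilde w$.
\end{proposition}

\begin{proof}
Put $\nu_w=\int_{-\infty}^0\e^{at}\<w(t)\>\,\d t$. Suppose that
$$
\|\nu_w-\nu_{\tilde w}\|_{\mathscr B}+\df(w)+\df(\tilde w)\le\e^{-(2a+L)T}.
$$
By (\ref{shadow}), Lemma \ref{occupation} applies to the solutions that start from $w(-T)$ and $\tilde w(-T)$. Hence $\|w(t)-\tilde w(t)\|\le C\e^{-T}$ on $[-T/4,0]$. For earlier times the weight $\e^{at}$ is below $\e^{-T}$. Therefore
\begin{equation}\label{measures}
\|w-\tilde w\|_a\le C\big(\|\nu_w-\nu_{\tilde w}\|_{\mathscr B}+\df(w)+\df(\tilde w)\big)^{1/(2a+L)}.
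\end{equation}

Choose an integer $k$ with $2^{-k}\le\e^{-(L+1)}$, put $\kappa=(a+L)(k+1)+1$, and let $\mathcal W_n=\{\nu_w:\df(w)\le\e^{-\kappa n}\}$ for $n\ge0$. By (\ref{shadow}) a chain of this defect is within $C\e^{-n}$ of a solution on $[-(k+1)n,0]$. That solution lies in $S(kn)B$ at time $-n$. By (H4) and (H3), it is within $C\e^{-n}$ on $[-n,0]$ of one of $C^{kn}$ fixed solutions. So $\mathcal W_n$ is covered by $C^{kn}$ balls of radius $C\e^{-n}$ with centres in $\mathcal W_n$.

Let $\mathcal M$ be the closure of the set of all these centres. The sets $\mathcal W_n$ decrease, so $\mathcal M$ is covered by $\sum_{i\le n}C^{ki}$ balls of radius $C\e^{-n}$. Thus $\mathcal M$ is compact and has finite box-counting dimension. Moreover $\dist(\nu_w,\mathcal M)\le C\,\df(w)^{1/\kappa}$ whenever $\df(w)\le1$.

Take $\Lambda$ from Theorem \ref{HM} and set $\phi(u)=\Lambda\<u\>$, so that $\Phi(w)=\Lambda\nu_w$. Approximating $\nu_w$ and $\nu_{\tilde w}$ by points of $\mathcal M$, we bound $\|\nu_w-\nu_{\tilde w}\|_{\mathscr B}$ by a positive power of $|\Phi(w)-\Phi(\tilde w)|+\df(w)+\df(\tilde w)$ when this quantity is at most $1$. Now use (\ref{measures}). When the quantity exceeds $1$ the claim is trivial.
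\end{proof}

\section{Approximate trajectories}

Having fixed $a$ and $b$, we introduce a much faster rate $\mu$. Put
$$
c=b/16,\qquad\Theta=(4a+8)/c,\qquad\mu=20\Theta.
$$
Let $P$ be a spectral projection of $A$ whose rank is finite but so large that
\begin{equation}\label{highmodes}
(\Lip f)\int_0^\infty\e^{\mu t}\|A^\alpha\e^{-At}(I-P)\|\,\d t\le\tfrac12,
\end{equation}
and let $\HH=L^2((-\infty,0),\e^{2\mu t}\d t;PH)$. We write $\|\cdot\|_*$ for the norms of both $\HH$ and $\R^K\oplus\HH$.

A \emph{state} is a pair $x=(z,h)\in\R^K\times\UU$. We measure distances between states through their images $(z,Ph)\in\R^K\oplus\HH$. For $t\ge0$ define $x^t=(z^t,h^t)$ by continuing $h$ as a solution of (\ref{PDE}), putting $h^t=h(t+\cdot)$, and solving
$$
\frac{\d}{\d t}z^t=-az^t+\phi(h(t)),\qquad z^0=z.
$$
The image of $x^t$ is a $C^1$ curve in $\R^K\oplus\HH$. Its velocity and speed at $t=0$ are
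$$
\dot x=(-az+\phi(h(0)),P\dot h)\qquad\mbox{and}\qquad\omega(x)=\|\dot x\|_*.
$$

\begin{definition}\label{level}
Let $\res(h)={\rm ess\,sup}_{t\le0}\,\e^{(\mu-1)t}\|\eta(t)\|$, where $\eta$ is the residual of $h$. The \emph{level} of the state $x=(z,h)$ is
$$
\lambda(x)=\inf_w\max\Big\{\big(|z-\Phi(w)|+\df(w)\big)^2,\ \|h-w\|_a^{4/b},\ \res(h)^{1/(1+c)}\Big\},
$$
where $w$ ranges over the chains with $w(0)=h(0)$. We put $X_\delta=\{x:\lambda(x)\le\delta\}$.
\end{definition}

The level is finite, since $w$ may follow a solution in $\AA$ and jump at time $0$. We call a minimising chain a \emph{witness} for $x$. We argue as if witnesses always exist; the general case follows by using a minimising sequence.

The purpose of the witness is to separate two requirements. The vector $z$ must record some plausible distant past. This condition is not convex, but it is imposed only to the coarse accuracy $\lambda^{1/2}$. The history $h$ must solve the equation to the fine accuracy $\lambda^{1+c}$, but only in the recent past.

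\begin{lemma}\label{levels}
{\rm(i)} $\lambda(x^t)\le\e^{-at}\lambda(x)$.

{\rm(ii)} $X_0$ consists of the pairs $(\Phi(h),h)$ in which $h$ is a bounded solution. If $\lambda(x_n)\to0$ then a subsequence converges in $\|\cdot\|_*$ to a point of $X_0$.

{\rm(iii)} For every solution $u$ of (\ref{PDE}) there are a time $t_1$ and a state $x$ such that $h^t(0)=u(t_1+t)$ for all $t\ge0$.
\end{lemma}

\begin{proof}
(i) Continue $w$ by the same solution as $h$. Then $z-\Phi(w)$, $\df(w)$, and $\|h-w\|_a$ are multiplied by $\e^{-at}$, and $\res(h)$ by $\e^{-(\mu-1)t}$.

(ii) A bounded solution is its own witness. If $\lambda(x_n)\to0$ then, by (H1), a subsequence of the $h_n$ converges locally uniformly to a history $h$, and $h$ is a solution. The witnesses converge pointwise to $h$, so $z_n\to\Phi(h)$. This gives both assertions.

(iii) The function equal to $(t/t_1)u(t)$ on $[0,t_1]$ and to $0$ for $t<0$ has forcing $F=(t/t_1)f(u)+t_1^{-1}A^{-\alpha}u$ on $[0,t_1]$. Since $u$ is bounded, for large $t_1$ this function is a shifted history.
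\end{proof}

Whenever we compare two states $x=(z,h)$ and $\tilde x=(\tilde z,\tilde h)$ in $X_\delta$, it is understood that $0<\delta\le1$, and we write
$$
v=h-\tilde h\qquad\mbox{and}\qquad d=\|x-\tilde x\|_*+\delta.
$$
Note that $z$ and $\omega$ are bounded on $X_1$.

\begin{lemma}\label{basic}
For $x,\tilde x\in X_\delta$, $s\le0$, and $0\le t\le1$,
\begin{gather}
\|v(s)\|\le C\e^{-\mu s}d,\qquad\|v\|_a\le C(\delta^{b/4}+|z-\tilde z|^b),\label{pointwise}\\
\|\dot x-\dot{\tilde x}\|_*\le Cd,\qquad\|x^t-\tilde x^t\|_*\le Cd,\label{lipflow}\\
\|x^t-x\|_*\le Ct(\omega(x)+\delta),\qquad\|\dot x^t-\dot x\|_*\le C(t\omega(x)+\delta).\label{speed}
\end{gather}
\end{lemma}

\begin{proof}
In $L^2(\e^{2\mu s}\d s;H)$ the residuals have norm at most $C\delta$. By (\ref{highmodes}) and Young's inequality, the norm of $(I-P)v$ in this space is at most half that of $v$, plus $C\delta$. So $v$ has norm at most $Cd$. Applying (H2), and averaging over the initial time in $[s-1,s]$, gives the first part of (\ref{pointwise}). The second part follows from Proposition \ref{filter} applied to the two witnesses.

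Since $P\dot h=-APh+A^\alpha P(f(h)+\eta)$ and $P$ has finite rank, these bounds give the first part of (\ref{lipflow}). The remaining estimates follow from Gronwall's inequality, applied to the pairs $(x^t,\tilde x^t)$ and $(x^t,x)$, which lie in $X_\delta$.
\end{proof}

The next lemma says that $\lambda^2$ is almost convex at its own scale.

\begin{lemma}\label{convex}
Given $M,\epsilon>0$, the following holds for all sufficiently small $\sigma$. If $x,\tilde x\in X_\sigma$ and $\|x-\tilde x\|_*\le M\sigma$, then $\hat x=\frac12(x+\tilde x)$ satisfies
$$
\lambda(\hat x)^2\le\tfrac12\big(\lambda(x)^2+\lambda(\tilde x)^2\big)+\epsilon\sigma^2.
$$
\end{lemma}

\begin{proof}
Suppose that $\lambda(x)\le\lambda(\tilde x)$, and let $w$ and $\tilde w$ be witnesses. Let $\hat w$ be $w$ with its value at time $0$ changed to $\hat h(0)$. By (\ref{pointwise}) this adds at most $C\sigma$ to the defect, so
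$$
\big(|\hat z-\Phi(\hat w)|+\df(\hat w)\big)^2\le(\lambda(x)^{1/2}+C\sigma)^2\le\lambda(x)+o(\sigma).
$$
Proposition \ref{filter} gives $\|w-\tilde w\|_a\le C\sigma^{b/2}$, and hence
$$
\|\hat h-\hat w\|_a\le\tfrac12\big(\lambda(x)^{b/4}+\lambda(\tilde x)^{b/4}\big)+o(\sigma^{b/4}).
$$

The residual of $\hat h$ differs from $\frac12(\eta+\tilde\eta)$ by at most $C\|v(s)\|^2$. Put $s_0=2\log(1/\sigma)/(\mu-1)$. For $s\le-s_0$ we have $\e^{(\mu-1)s}\|v(s)\|^2\le C\sigma^2$, because $v$ is bounded. For $-s_0\le s\le0$ we multiply the two bounds in (\ref{pointwise}) and use $(a+1)/(\mu-1)\le c$ to obtain
$$
\e^{(\mu-1)s}\|v(s)\|^2\le C\sigma^{1+4c}\e^{(a+1)s_0}\le C\sigma^{1+2c}.
$$
Therefore
$$
\res(\hat h)\le\tfrac12\big(\lambda(x)^{1+c}+\lambda(\tilde x)^{1+c}\big)+o(\sigma^{1+c}).
$$
The power means with exponents $b/4$ and $1+c$ are at most the quadratic mean. So each of the three terms in Definition \ref{level} is at most the quadratic mean of $\lambda(x)$ and $\lambda(\tilde x)$, plus $o(\sigma)$.
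\end{proof}

\section{Embedding approximate trajectories in Euclidean spaces}

We cut the past into dyadic pieces. Put
$$
T_k=2^k\qquad\mbox{and}\qquad r_k=\e^{-\Theta T_k},\qquad\mbox{so that}\qquad r_{k+1}=r_k^2.
$$
For a function $v$ on $(-\infty,0]$ write $v_k$, $v_{\le k}$, $v_{>k}$, and $v_{(j,k]}$ for the restrictions of $Pv$ to $[-T_k,-T_{k-1}]$, $[-T_k,0]$, $(-\infty,-T_k]$, and $[-T_k,-T_j]$, regarded as elements of $\HH$. Let $\HH_k$ and $\HH_{\le k}$ be the corresponding subspaces. Since $\mu=20\Theta$, every history satisfies
\begin{equation}\label{tiny}
\|h_k\|_*+\|(\dot h)_k\|_*\le Cr_k^{10}.
\end{equation}
The symbol $\epsilon_j$ denotes a quantity that decreases to zero as $j\to\infty$ and does not depend on the states involved. A \emph{$k$-cube} is an open cube $Q\subset\R^K$ of side $2r_k$ whose centre $z_Q$ lies in $r_k\mathbb Z^K$.

\subsection{Differences lie close to planes of bounded dimension}

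\begin{lemma}\label{planes}
There is an integer $m$ such that to each $k$-cube $Q$, $k\ge1$, we can assign a subspace $E_Q\subset\HH_{\le k}$ of dimension at most $m$ with the following property. If $x,\tilde x\in X_\delta$, $\delta\le r_k^2$, and $z,\tilde z$ are within $r_k$ of $Q$, then
$$
\dist(v_{\le k},E_Q)\le C\e^{-T_k}d.
$$
\end{lemma}

\begin{proof}
Write $T=T_k$. Fix a state $(z_0,h_0)\in X_{r_k^2}$ with $z_0$ within $r_k$ of $Q$; if there is none take $E_Q=\{0\}$. By (\ref{pointwise}), on $[-4T,0]$ both $h$ and $\tilde h$ are within $Cr_k^{b/2}\e^{4aT}\le C\e^{-8T}$ of $h_0$. Also $\delta^{1+c}\le r_k^{2c}d\le\e^{-8T}d$. Hence on this interval
$$
\dot v+Av=A^\alpha(Df(h_0)v+G),\qquad\|G(t)\|\le C\e^{-8T}\e^{-\mu t}d.
$$
Let $U(t,s)$ be the solution operator of this linear equation with $G=0$. By (H2),
\begin{equation}\label{linearised}
\|v(t)-U(t,-i)v(-i)\|\le C\e^{-8T}\e^{\mu i}d,\qquad t\in[-i,1-i],\quad1\le i\le4T.
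\end{equation}

Define $\xi\in\ell^2(\{0,\ldots,4T\};H)$ by $\xi_i=\e^{-(\mu+1)i}v(-i)$, and define an operator $\mathcal B$ on this space by
$$
(\mathcal B\xi)_{i-1}=\e^{\mu+1}U(1-i,-i)\xi_i,\qquad(\mathcal B\xi)_{4T}=0.
$$
By (\ref{linearised}) and (\ref{pointwise}), $\|(I-\mathcal B)\xi\|\le C\e^{-4T}d$.

By the smoothing estimate in (H2), each block of $\mathcal B$ is the sum of an operator of norm at most $C$ and rank at most $m'$, and an operator of norm at most $\frac12$. Here $m'$ does not depend on $Q$ or $k$. Write $\mathcal B=\mathcal B'+\mathcal B''$ accordingly. Then
$$
I-\mathcal B=(I-\mathcal B'')(I-\mathcal K),\qquad\mathcal K=(I-\mathcal B'')^{-1}\mathcal B',
$$
and $\|(I-\mathcal K)\xi\|\le C\e^{-4T}d$.

The operator $\mathcal K$ is strictly triangular, and so nilpotent. The ranges of $\mathcal K$ and $\mathcal K^*$ span a space $W$ of dimension at most $8m'T$. The operator $I-\mathcal K$ is the identity on $W^\perp$, and it preserves $W$, where it has determinant $1$. Its singular values on $W$ therefore have product $1$, and each is at most some constant $C_*\ge2$. It follows that at most $m:=\lceil8m'\log C_*\rceil$ of them are smaller than $\e^{-T}$. If $E'$ is the span of the corresponding right singular vectors, then $\dist(\xi,E')\le C\e^{-3T}d$.

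Finally, send $\xi$ to the function that equals $\e^{(\mu+1)i}PU(t,-i)\xi_i$ on $[-i,1-i)$ for $1\le i\le T$. This linear map into $\HH_{\le k}$ has norm at most $C\e^T$, and by (\ref{linearised}) the image of our $\xi$ is within $C\e^{-T}d$ of $v_{\le k}$. Let $E_Q$ be the image of $E'$.
\end{proof}

We say that $v\in\HH$ is \emph{$d$-flat at $(z,k)$} if $\|v\|_*\le d$ and $\dist(v_{\le i},E_Q)\le\e^{-T_i}d$ for every $i\le k$ and every $i$-cube $Q$ that contains $z$. This is a convex condition on $v$. By Lemma \ref{planes}, if two states have level at most $r_k^2$ and their first components are within $r_k$ of $z$, then the difference of their histories is $Cd$-flat at $(z,k)$.

\subsection{An almost isometric embedding}

\begin{lemma}\label{Nash}
There is an integer $n$ with the following property. For all $k>j\ge1$ and $z\in\R^K$ there are linear maps $L_{j,k}(z):\HH_k\to\R^n$ of norm at most $1$, with Lipschitz constant at most $C/r_k$ in $z$, such that
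$$
\Big|\sum_{j<i<k}L_{j,i}(z)v_i+\vartheta L_{j,k}(z)v_k\Big|^2=\sum_{j<i<k}\|v_i\|_*^2+\vartheta^2\|v_k\|_*^2+O(\epsilon_jd^2)
$$
whenever $v$ is $d$-flat at $(z,k)$ and $0\le\vartheta\le1$.
\end{lemma}

\begin{proof}
Take $n=(3^K+1)m$, fix $j$, and proceed by induction on $k$. The operator $S(z)v=\sum_{j<i<k}L_{j,i}(z)v_i$ has norm at most $k$ and Lipschitz constant at most $C/r_{k-1}$.

For each $k$-cube $Q$ let $P_Q:\HH_k\to\R^m$ be the orthogonal projection onto $\{v_k:v\in E_Q\}$ followed by a linear isometry. Choose, one cube after another, linear isometries $O_Q:\R^m\to\R^n$ such that the range of $O_Q$ is orthogonal to $S(z_Q)E_Q$, and to the range of $O_{Q'}$ for every other $k$-cube $Q'$ that meets $Q$. There are fewer than $3^K$ such cubes, so this is possible. Take functions $\chi_Q$ that vanish outside $Q$, have Lipschitz constant $C/r_k$, and satisfy $\sum\chi_Q^2=1$. Put
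$$
L_{j,k}(z)=\sum_Q\chi_Q(z)O_QP_Q.
$$

If $v$ is $d$-flat at $(z,k)$ then
$$
|L_{j,k}(z)v_k|^2=\sum_Q\chi_Q(z)^2|P_Qv_k|^2=\|v_k\|_*^2+O(\e^{-2T_k}d^2).
$$
For $z\in Q$ we have $\|S(z)-S(z_Q)\|\le Cr_k/r_{k-1}=Cr_{k-1}$. So $S(z)v$ is within $C(r_{k-1}+k\e^{-T_k})d$ of $S(z_Q)E_Q$, and
$$
|S(z)v\cdot L_{j,k}(z)v_k|\le C(r_{k-1}+k\e^{-T_k})d^2.
$$
The sum of these errors over $k>j$ is $\epsilon_jd^2$.
\end{proof}

For a state $x=(z,h)$ define
$$
g_j(x)=\sum_{k>j}L_{j,k}(z)h_k.
$$
Let $k(d)$ be the largest $k$ with $r_k^3\ge d$, or $0$ if there is none. By (\ref{tiny}), the pieces beyond $k(d)$ are negligible:
\begin{equation}\label{negligible}
\sum_{k>\max(j,k(d))}\big(\|h_k\|_*+\|\tilde h_k\|_*\big)\le\epsilon_jd.
\end{equation}

\begin{lemma}\label{static}
For $x,\tilde x\in X_\delta$ and $s,t\ge0$,
\begin{gather}
g_j(x)-g_j(\tilde x)=\sum_{k>j}L_{j,k}(z)v_k+O(\epsilon_jd),\label{glinear}\\
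|g_j(x)-g_j(\tilde x)|=\|v_{>j}\|_*+O(\epsilon_jd),\label{gisom}\\
|g_j(x)|\le Cr_{j+1}^{10},\qquad|g_j(x^t)-g_j(x^s)|\le Cr_{j+1}^9|t-s|.\label{gsmall}
\end{gather}
\end{lemma}

\begin{proof}
The error in (\ref{glinear}) is $\sum_{k>j}(L_{j,k}(z)-L_{j,k}(\tilde z))\tilde h_k$, which is at most $C\sum_{k>j}r_k^9d$. Since $Pv$ is $Cd$-flat at $(z,k(d))$, Lemma \ref{Nash} and (\ref{negligible}) give (\ref{gisom}). The bounds in (\ref{gsmall}) follow from (\ref{tiny}) and the boundedness of $\omega$.
\end{proof}

On the bounded interval $[-T_j,0]$ the inclusion $H^1\subset L^2$ is compact for functions with values in $PH$. So by (\ref{lipflow}) there is an orthogonal projection $\Pi_j$ of $\HH$ onto a finite-dimensional subspace of $\HH_{\le j}$ such that
\begin{equation}\label{recent}
\|v_{\le j}-\Pi_jPv\|_*\le\epsilon_jd\qquad\mbox{for all}\quad x,\tilde x\in X_\delta.
\end{equation}
Thus $x\mapsto(z,\Pi_jPh,g_j(x))$ preserves distances up to an error $\epsilon_jd$. Fix a $j$ for which this error is at most $d/4$, and count points in the resulting Euclidean space. We obtain the following.

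\begin{corollary}\label{doubling}
For each $M$ there is a bound, independent of $\rho\in(0,1]$, on the cardinality of any $\rho$-separated subset of $X_\rho$ of diameter at most $M\rho$.
\end{corollary}

\section{Differentiability along the flow}

The maps $L_{j,k}(z^t)$ oscillate rapidly in $t$ unless the speed is small compared with $r_k$. So $g_j$ cannot be used directly as a coordinate for a Lipschitz ODE. We keep the pieces for which the motion is slow, and evaluate the others on cross-sections to the flow.

\begin{proposition}\label{embedding}
There is a constant $C_0\ge1$ with the following property. For every $\epsilon>0$ there are an integer $N$ and bounded maps $e,\dot e:X_1\to\R^N$, with $e(x^t)-e(x)=\int_0^t\dot e(x^s)\,\d s$, such that for all $x,\tilde x\in X_\delta$
\begin{enumerate}
\item[(i)] $\|x-\tilde x\|_*\le C_0(|e(x)-e(\tilde x)|+\delta)$;
\item[(ii)] $|e(x)-e(\tilde x)|+|\dot e(x)-\dot e(\tilde x)|\le C_0d$; and
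\item[(iii)] if $\hat x=\frac12(x+\tilde x)$ lies in $X_\delta$ then $|e(\hat x)-\frac12(e(x)+e(\tilde x))|\le\epsilon d$.
\end{enumerate}
\end{proposition}

It is essential that $C_0$ does not depend on $\epsilon$.

\begin{proof}
We choose a small $\tau>0$, then a small $t_0\le\tau^2$, and then a large $j$. Constants $C$ do not depend on $t_0$ or $j$, and $\epsilon_j$ may depend on $\tau$. For $s\ge0$ let
$$
\kappa(s)=\sup\big(\{j\}\cup\{k:r_k^2\ge s\}\big),
$$
so that $r_{\kappa(s)+1}^2<s$ when $s>0$.

\emph{Step 1: the slow pieces.} Let $\psi$ equal $1$ on $[0,4]$, vanish on $[8,\infty)$, and be linear in between. Put $\psi_k(x)=\psi(\omega(x)/r_k^2)$ and
$$
G_0(x)=\sum_{k>j}\psi_k(x)L_{j,k}(z)h_k.
$$
The sequence $\psi_k(x)$ is non-increasing, has at most one term in $(0,1)$, and equals $1$ for $j<k\le\kappa(\omega(x)/4)$. By (\ref{lipflow}), $|\psi_k(x)-\psi_k(\tilde x)|\le Cd/r_k^2$. So, as in Lemma \ref{static},
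\begin{equation}\label{slow}
G_0(x)-G_0(\tilde x)=\sum_{k>j}\psi_k(x)L_{j,k}(z)v_k+O(\epsilon_jd).
\end{equation}
The terms with $k>k(d)$ may be dropped, and then Lemma \ref{Nash} shows that $|G_0(x)-G_0(\tilde x)|\le Cd$.

\emph{Step 2: flow boxes.} Call $x\in X_1$ \emph{fast} if $\omega(x)>0$ and $\lambda(x)\le\tau^2\omega(x)$. Choose a maximal family of fast states, which we call \emph{centres}, such that distinct centres satisfy $\|p-q\|_*\ge\frac\tau{10}\min(\omega(p),\omega(q))$. For a centre $p$ write $\omega_p=\omega(p)$ and define
$$
D_p=\{x\in X_1:\ \|x-p\|_*<\tau\omega_p,\ \lambda(x)\le\tau\omega_p\}.
$$
If $\tau$ is small enough then (\ref{lipflow}) and (\ref{speed}) give
\begin{equation}\label{parallel}
\|\dot x^t-\dot p\|_*\le\omega_p/2\qquad\mbox{for}\quad x\in D_p,\quad0\le t\le10\tau.
\end{equation}

If $D_q$ meets $D_p$ it follows that $\omega_p/3\le\omega_q\le3\omega_p$ and $\|p-q\|_*\le4\tau\omega_p$. Such centres $q$ are $\rho$-separated, with $\rho=\tau\omega_p/30$, and they lie in $X_\rho$ if $\tau\le1/90$. By Corollary \ref{doubling} their number is bounded independently of $p$. We can therefore colour the centres with finitely many colours $1,\ldots,I$ so that boxes of the same colour are disjoint. The colouring does not depend on $j$.

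Let $x\in D_p$. By (\ref{parallel}), the function $t\mapsto(x^t-p,\dot p)_*/\omega_p^2$ has derivative in $[\frac12,\frac32]$ on $[0,10\tau]$, and it starts in $(-\tau,\tau)$. So on this interval it takes the value $3\tau$ exactly once, at a time $\theta_p(x)\in(\tau,8\tau)$. By (\ref{lipflow}) and by uniqueness,
\begin{equation}\label{phase}
|\theta_p(x)-\theta_p(\tilde x)|\le Cd/\omega_p\qquad\mbox{and}\qquad\theta_p(x^t)=\theta_p(x)-t,
\end{equation}
provided that $\tilde x,x^t\in D_p$ and $0\le t\le\tau$.

Put $j_p=\kappa(\omega_p)$. For $x\in D_p$ define
$$
\chi_p(x)=1-\frac{\|x-p\|_*}{\tau\omega_p},\qquad G_p(x)=\chi_p(x)\,g_{j_p}\big(x^{\theta_p(x)}\big),
$$
and let both functions vanish outside $D_p$. We claim that for all $x,\tilde x\in X_\delta$
\begin{equation}\label{box}
G_p(x)-G_p(\tilde x)=\chi_p(x)\big[g_{j_p}(x^\theta)-g_{j_p}(\tilde x^\theta)\big]+O(\epsilon_jd),\qquad\theta=\theta_p(x),
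\end{equation}
where the first term on the right is absent if $x\notin D_p$.

Since $r_{j_p+1}^2<\omega_p$, (\ref{gsmall}) shows that $\epsilon_j\omega_p$ bounds both $|g_{j_p}|$ and its Lipschitz constant along the flow. If $d\ge\tau\omega_p$, every term in (\ref{box}) is therefore $O(\epsilon_jd)$. If $d<\tau\omega_p$ then both states have level below $\tau\omega_p$, so $|\chi_p(x)-\chi_p(\tilde x)|\le d/(\tau\omega_p)$. When both states lie in $D_p$, the claim follows from this and (\ref{phase}). When only one does, its value of $\chi_p$ is at most $d/(\tau\omega_p)$, and again every term is $O(\epsilon_jd)$.

For each colour $i$ let $G_i$ be the sum of the $G_p$ over the centres of that colour. At most two boxes contribute to $G_i(x)-G_i(\tilde x)$. So (\ref{box}), (\ref{gisom}), and (\ref{lipflow}) give $|G_i(x)-G_i(\tilde x)|\le Cd$.

\emph{Step 3: definition of $e$, and proof of {\rm(ii)} and {\rm(iii)}.} For $0\le i\le I$ put $\bar G_i(x)=t_0^{-1}\int_0^{t_0}G_i(x^t)\,\d t$. Define
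$$
e(x)=\big(z,\ \Pi_jPh,\ \bar G_0(x),\ldots,\bar G_I(x)\big).
$$
The first two components of $\dot e(x)$ are projections of $\dot x$, and the others are $(G_i(x^{t_0})-G_i(x))/t_0$. Thus (ii) holds, with a constant that depends on $t_0$ but not on $j$.

The first two components of $e$ are linear. For the others, combine (\ref{slow}) and (\ref{box}) with (\ref{glinear}). For $t\le t_0$ they give
$$
G_i(x^t)-G_i(\tilde x^t)=\mathcal L(h-\tilde h)+O(\epsilon_jd),
$$
where $\mathcal L$ is linear and depends only on $x$, $t$, and $i$. Here we use that $t_0+8\tau\le T_j$, so that the pieces which occur are translates of parts of $h$ and $\tilde h$, and do not involve their continuations. Applying this to $\tilde x$ and to $\hat x$ gives (iii) once $j$ is large.

\emph{Step 4: proof of {\rm(i)}.} Write $\omega=\omega(x)$, $\kappa=\kappa(\omega/4)$, and $v^t=P(h^t-\tilde h^t)$. We first show that
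\begin{equation}\label{lowerslow}
\|v_{(j,\kappa]}\|_*\le|\bar G_0(x)-\bar G_0(\tilde x)|+C(t_0+\epsilon_j)d.
\end{equation}
Let $t\le t_0$ and $j<k\le k(d)$. Then $\delta\le r_k^3$, so (\ref{speed}) gives $|\omega(x^t)-\omega|\le C(t_0\omega+r_k^3)$. Hence $\psi_k(x^t)=\psi_k(x)$ unless $2<\omega/r_k^2<16$. This exception occurs for at most one $k$, and then the two values differ by at most $C(t_0+r_k)$. If $\psi_k(x)\ne0$ then $z^t$ and $\tilde z^t$ are within $Cr_k^2$ of $z$. In that case $\|L_{j,k}(z^t)-L_{j,k}(z)\|\le Cr_k$, and $v^t$ is $Cd$-flat at $(z,k)$.

Averaging (\ref{slow}) along the flow, we obtain
$$
\bar G_0(x)-\bar G_0(\tilde x)=\sum_{j<k\le k(d)}\psi_k(x)L_{j,k}(z)\bar v_k+O\big((t_0+\epsilon_j)d\big),\qquad\bar v=\frac1{t_0}\int_0^{t_0}v^t\,\d t.
$$
Flatness is a convex condition, so Lemma \ref{Nash} applies to this sum. Also $\|\bar v-Pv\|_*\le Ct_0d$ by (\ref{lipflow}). Together with (\ref{negligible}) this proves (\ref{lowerslow}).

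Next we show that
\begin{equation}\label{lowerfast}
\|v_{>\kappa}\|_*\le C\max_{1\le i\le I}|\bar G_i(x)-\bar G_i(\tilde x)|+\epsilon_jd.
\end{equation}
If $d\ge\tau^2\omega$ this follows from (\ref{tiny}), because $r_k^2<\omega\le\tau^{-2}d$ for $k>\kappa$. Otherwise $x$ is fast, and by maximality there is a centre $p$ with $\|x-p\|_*<\tau\omega_p/10$. For small $\tau$, (\ref{lipflow}) gives $\omega\le2\omega_p$, and so $j_p\le\kappa$. Since $t_0\le\tau^2$, for $t\le t_0$ both $x^t$ and $\tilde x^t$ lie in $D_p$, and $\chi_p(x^t)\ge\frac12$.

Let $i$ be the colour of $p$ and put $\theta=\theta_p(x)$. By (\ref{phase}), the bracket in (\ref{box}) for the pair $x^t,\tilde x^t$ does not depend on $t$. Therefore, using (\ref{gisom}),
$$
|\bar G_i(x)-\bar G_i(\tilde x)|\ge\tfrac12|g_{j_p}(x^\theta)-g_{j_p}(\tilde x^\theta)|-\epsilon_jd\ge\tfrac12\|(v^\theta)_{>j_p}\|_*-\epsilon_jd.
$$
Since $\|(v^\theta)_{>j_p}\|_*\ge\e^{-\mu\theta}\|v_{>j_p}\|_*$, we obtain (\ref{lowerfast}).

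Adding (\ref{recent}), (\ref{lowerslow}), and (\ref{lowerfast}) gives
$$
\|x-\tilde x\|_*\le C|e(x)-e(\tilde x)|+C(t_0+\epsilon_j)d.
$$
Fix $t_0$ so that $Ct_0\le\frac14$. Then (i) holds for all large $j$, with a constant that does not depend on $j$.
\end{proof}

\section{Making the embedded attractor attract}

We need to extend maps that are Lipschitz only up to an error. This follows from Kirszbraun's theorem, which says that a Lipschitz map from a subset of a Hilbert space into a Hilbert space extends to the whole space with the same constant (see Valentine, 1945).

\begin{lemma}\label{extension}
Let $p_i\in\R^N$, $s_i\ge0$, and points $q_i$ of a Hilbert space be indexed by a set $\mathcal I$. Suppose that $\|q_i-q_k\|\le M(|p_i-p_k|+s_i+s_k)$ for all $i,k$. Then there is a $2M$-Lipschitz map $F$ on $\R^N$ with $\|F(p_i)-q_i\|\le2Ms_i$ for all $i$.
\end{lemma}

\begin{proof}
Let $(n_i)$ be the standard basis of $\ell^2(\mathcal I)$. The map $(p_i,s_in_i)\mapsto q_i$ is $2M$-Lipschitz on a subset of $\R^N\oplus\ell^2(\mathcal I)$. Extend it to the whole space and restrict to $\R^N\oplus\{0\}$.
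\end{proof}

For an embedding $e$ as in Proposition \ref{embedding}, define
$$
\ell(y)=\inf_{x\in X_1}\big(|y-e(x)|^2+\lambda(x)^2\big)^{1/2}.
$$
This function is $1$-Lipschitz and proper. By Lemma \ref{levels}(ii) and Proposition \ref{embedding}(ii), its zero set is $e(X_0)$.

\begin{proposition}\label{local}
For a suitable choice of $e$ there are Lipschitz maps $V_1:\R^N\to\R^N$ and $J_1:\R^N\to H$, and a $\sigma_1\in(0,1)$, such that
\begin{equation}\label{consistent}
|V_1(e(x))-\dot e(x)|+\|J_1(e(x))-h(0)\|\le C\lambda(x)\qquad\mbox{for all}\quad x\in X_{\sigma_1},
\end{equation}
and such that every solution of $\dot y=V_1(y)$ with $\ell(y(0))<\sigma_1$ satisfies
$$
\ell(y(t))\le\e^{-at/2}\ell(y(0))\qquad\mbox{for all}\quad t\ge0.
$$
\end{proposition}

\begin{proof}
Let $0<\epsilon\le1/10$, to be fixed below, and take $e$ from Proposition \ref{embedding}. Parts (i) and (ii) of that proposition, with Lemma \ref{extension}, give a $C_1$-Lipschitz vector field $V_0$ such that
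$$
|V_0(e(x))-\dot e(x)|\le C_1\lambda(x),\qquad x\in X_1.
$$
Here $C_1=2C_0(C_0+1)$ does not depend on $\epsilon$. Using (\ref{pointwise}) in place of (ii), we obtain $J_1$ in the same way.

Suppose that $0<\ell(y)\le\sigma_1$, and write $\ell=\ell(y)$. Call $x$ \emph{nearly optimal} for $y$ if $|y-e(x)|^2+\lambda(x)^2\le(1+10\epsilon)\ell^2$. We claim that if $\sigma_1$ is small, then any two nearly optimal states satisfy
\begin{equation}\label{unique}
|e(x)-e(\tilde x)|\le C_2\sqrt\epsilon\,\ell,
\end{equation}
where $C_2$ depends only on $C_0$. Indeed, both states lie in $X_{2\ell}$, and $\|x-\tilde x\|_*\le6C_0\ell$. So Lemma \ref{convex} applies to their midpoint $\hat x$ with $\sigma=2\ell$, and Proposition \ref{embedding}(iii) applies with $\delta=4\ell$. The parallelogram law then gives
$$
\ell^2\le|y-e(\hat x)|^2+\lambda(\hat x)^2\le(1+C\epsilon)\ell^2-\tfrac14|e(x)-e(\tilde x)|^2,
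$$
with $C$ depending only on $C_0$. This is (\ref{unique}).

For each such $y$ choose $x_y$ with $|y-e(x_y)|^2+\lambda(x_y)^2\le(1+\epsilon)\ell(y)^2$, and put $\zeta(y)=e(x_y)$. If $\ell(y)=0$ put $\zeta(y)=y$. When $|y-y'|\le\epsilon\ell(y)$ and $\ell(y)>0$, the state $x_{y'}$ is nearly optimal for $y$, and (\ref{unique}) applies. In all other cases
$$
|\zeta(y)-\zeta(y')|\le|y-y'|+2\ell(y)+2\ell(y')\le5\epsilon^{-1}|y-y'|.
$$
So Lemma \ref{extension} applies with $M=5/\epsilon$ and errors $s_y=C_2\epsilon^{3/2}\ell(y)$. It gives a Lipschitz map $Z:\R^N\to\R^N$ such that $Z(y)=y$ on $e(X_0)$ and
\begin{equation}\label{nearest}
|Z(y)-e(x)|\le11C_2\sqrt\epsilon\,\ell(y)\qquad\mbox{whenever $x$ is nearly optimal for $y$.}
\end{equation}

Now define
$$
V_1(y)=V_0(y)+\Gamma(Z(y)-y),\qquad\Gamma=C_1+C_1^2/a+a.
$$
Since $\Gamma$ and $C_2$ do not depend on $\epsilon$, we may fix $\epsilon$ so that $22C_2\Gamma\sqrt\epsilon\le a/4$. We have $|Z(y)-y|\le C\ell(y)$ and $\ell(e(x))\le\lambda(x)$, so (\ref{consistent}) holds. In particular $e(x^t)$ solves $\dot y=V_1(y)$ for every $x\in X_0$, and so $e(X_0)$ is invariant.

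Let $y(t)$ be a solution with $0<\ell:=\ell(y(0))<\sigma_1$, and let $x$ be nearly optimal for $y(0)$. Write $D=|y(0)-e(x)|$ and $\lambda=\lambda(x)$. By Lemma \ref{levels}(i),
$$
\ell(y(t))^2\le F(t):=|y(t)-e(x^t)|^2+\e^{-2at}\lambda^2.
$$
Both $y(t)$ and $e(x^t)$ are Lipschitz in $t\in[0,1]$, uniformly in $x$. Using (\ref{nearest}), for almost every such $t$ we have
\begin{align*}
\tfrac12F'(t)&\le C_1D^2+C_1D\lambda-\Gamma D^2+11C_2\Gamma\sqrt\epsilon\,\ell D-a\lambda^2+O(t)\\
&\le-\tfrac34a(D^2+\lambda^2)+\tfrac14a\ell^2+O(t)\le-\tfrac12a\ell^2+O(t).
\end{align*}
Integrating, and taking the infimum over $x$, gives $\ell(y(t))^2\le(1-at)\ell^2+O(t^2)$. So the upper right derivative of $\ell^2$ along solutions is at most $-a\ell^2$, which completes the proof.
\end{proof}

\section{Finite-dimensional dynamics}

Two more tools are needed. The first is an ODE whose attractor is a point and which can produce any exponentially decaying sequence of pulses.

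\begin{lemma}\label{generator}
Let $\Sigma\subset\R^N$ be finite, let $\tau_1>0$, and let $\chi\in C_c^\infty(0,\tau_1)$. There are Lipschitz maps $W:\R^q\to\R^q$ and $\Xi:\R^q\to\R^N$, with $\Xi(0)=0$, such that all solutions of $\dot\xi=W(\xi)$ satisfy $|\xi(t)|=\e^{-2\gamma t}|\xi(0)|$. For every sequence $(c_i)_{i\ge0}$ in $\Sigma$ there is a solution with
$$
\Xi(\xi(t))=\e^{-2\gamma t}\chi(t-i\tau_1)c_i,\qquad i\tau_1\le t\le(i+1)\tau_1,\quad i\ge0.
$$
\end{lemma}

\begin{proof}
Take a diffeomorphism of the two-sphere that has a horseshoe with one strip for each element of $\Sigma$ (Smale, 1967). Suspend it with return time $\tau_1$, and embed the suspension in a sphere $S^{q-1}$. Extend the suspension flow to a smooth vector field $W_0$ on $S^{q-1}$. Choose a smooth map $\Xi_0:S^{q-1}\to\R^N$ that equals $\chi(s)c$ at height $s$ above the strip labelled $c$. Every sequence in $\Sigma$ is the itinerary of some orbit. Put
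$$
W(\xi)=-2\gamma\xi+|\xi|W_0(\xi/|\xi|),\qquad\Xi(\xi)=|\xi|\,\Xi_0(\xi/|\xi|).
$$
These maps are homogeneous of degree one and smooth away from the origin, so they are Lipschitz.
\end{proof}

The second tool turns a local attractor into a global one. Similar arguments appear in Wilson (1967) and Pinto de Moura et al.\ (2011). A compact subset of $\R^n$ has \emph{trivial shape} if it is contractible in each of its neighbourhoods. This property is topological, and the global attractor of a semigroup on $H$ has it (see Robinson \& S\'anchez-Gabites, 2013, Section 3).

\begin{lemma}\label{global}
Let $Y$ be a Lipschitz vector field on $\R^n$, $n\ge5$. Let $\ell_1\ge0$ be a proper Lipschitz function whose zero set has trivial shape, and suppose that $\ell_1(p(t))\le\e^{-\gamma t}\ell_1(p(0))$ for all solutions of $\dot p=Y(p)$ with $\ell_1(p(0))<\sigma$. Then there are a compact neighbourhood $U'\subset\{\ell_1<\sigma\}\times\R$ of $\{\ell_1=0\}\times\{0\}$, a diffeomorphism $\Psi$ of $\R^{n+1}$, and a globally Lipschitz vector field $V$ on $\R^{n+1}$ such that
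\begin{enumerate}
\item[(i)] $\Psi$ maps $U'$ onto the closed unit ball, and carries the vector field $(Y(p),-\gamma s)$ on $U'$ to $V$; and
\item[(ii)] $V(y)\cdot y\le-c_0|y|^2$ for $|y|\ge1$, for some $c_0>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Almost everywhere on $\{\ell_1<\sigma\}$ we have $\nabla\ell_1\cdot Y\le-\gamma\ell_1$. Mollifying $\ell_1$ gives a smooth $\tilde\ell\ge0$ with $|\tilde\ell-\ell_1|\le\sigma/8$ and
$$
\nabla\tilde\ell\cdot Y\le-\gamma\tilde\ell+\gamma\sigma/8\qquad\mbox{on}\quad U=\{\tilde\ell\le\sigma/2\}.
$$
So $U$ and $U'=\{(p,s):\tilde\ell(p)+s^2\le\sigma/2\}$ are compact smooth manifolds, and the respective vector fields point strictly inwards along their boundaries.

A contraction of $\{\ell_1=0\}$ in the interior of $U$ extends to a neighbourhood of this set, and the flow deforms $U$ into that neighbourhood. Hence $U$ is contractible, and so is $U'$. By Lefschetz duality $\partial U$ is connected. Since $\partial U'$ is the double of $U$, it is simply connected by van Kampen's theorem.

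A compact contractible smooth manifold of dimension at least six with simply connected boundary is diffeomorphic to a ball (Milnor, 1965, Section 9). Any smoothly embedded closed ball of full dimension in $\R^{n+1}$ is carried to the unit ball by a diffeomorphism $\Psi$ of $\R^{n+1}$ (Palais, 1960). The transported vector field $V_*$ is locally Lipschitz, and satisfies $V_*(y)\cdot y<0$ on some shell $1\le|y|\le1+\rho$. Take $V=\chi V_*-(1-\chi)y$, where $\chi$ is a smooth cut-off that equals $1$ on the unit ball and vanishes for $|y|\ge1+\rho$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $\AA$ be the global attractor of (\ref{PDE}), and suppose that $S(t)$ is injective on $\AA$ for every $t>0$. For any $\gamma>0$ there are an integer $N$ and globally Lipschitz maps
$$
V:\R^N\to\R^N\qquad\mbox{and}\qquad J:\R^N\to H
$$
such that the equation $\dot y=V(y)$ has the following properties.
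\begin{enumerate}
\item[(i)] It has a global attractor $A_V$, the map $J$ is a homeomorphism of $A_V$ onto $\AA$, and $Jy(t)=S(t)Jy(0)$ for every solution in $A_V$ and all $t\ge0$.
\item[(ii)] For every solution $u$ of (\ref{PDE}) there are a solution $y$ and a constant $C$ such that
$$
\|u(t)-Jy(t)\|\le C\e^{-\gamma t}\qquad\mbox{for all}\quad t\ge0.
$$
\item[(iii)] For every solution $y$ there is a constant $C$ such that
$$
\|Jy(t+s)-S(s)Jy(t)\|\le C\e^{-\gamma t}\qquad\mbox{for all}\quad t\ge0,\quad0\le s\le1.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Take $e$, $V_1$, $J_1$, and $\sigma_1$ from Proposition \ref{local}, and denote points of the space in which $e$ takes its values by $p$. Choose $\tau_1$ so that $(\Lip V_1+2\gamma)\tau_1\le1/16$, a function $\chi\ge0$ in $C_c^\infty(0,\tau_1)$ with integral $1$, and a finite $\frac14$-net $\Sigma$ in the closed unit ball. With $W$ and $\Xi$ from Lemma \ref{generator}, where we may take $q\ge5$, consider the system
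\begin{equation}\label{coupled}
\dot p=V_1(p)+\Xi(\xi),\qquad\dot\xi=W(\xi).
\end{equation}
While $\ell(p)<\sigma_1$, the upper right derivative of $\ell(p)$ is at most $-\frac a2\ell(p)+|\Xi(\xi)|$. So if $M=1+\Lip\,\Xi/\gamma$, the function $\ell_1(p,\xi)=\ell(p)+M|\xi|$ decays at least at the rate $\gamma$ on $\{\ell_1<\sigma_1\}$.

The zero set of $\ell_1$ is the compact set $e(X_0)\times\{0\}$. By (\ref{consistent}), the solutions in this set are the curves $(e(x^t),0)$, and $J_1(e(x))=h(0)$ for $x\in X_0$. By Lemma \ref{levels}(ii) and injectivity, $x\mapsto h(0)$ is a bijection of $X_0$ onto $\AA$. So $J_1$ is a homeomorphism of $e(X_0)$ onto $\AA$ that conjugates the flows. In particular the zero set of $\ell_1$ has trivial shape.

Apply Lemma \ref{global} to (\ref{coupled}) to obtain $U'$, $\Psi$, and $V$, and from now on let $N$ be the dimension of the space on which $V$ is defined. On the unit ball put $J(\Psi(p,\xi,s))=J_1(p)$. Extend $J$ to $\R^N$ by composing with the radial retraction onto the ball.

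(i) Every bounded set enters the unit ball in finite time and stays there. Inside the ball $\ell_1+|s|$ decays uniformly. So the compact invariant set $A_V=\Psi(e(X_0)\times\{0\}\times\{0\})$ is the global attractor, and (i) follows.

(ii) Let $u$ be a solution, and take $t_1$ and $x$ from Lemma \ref{levels}(iii). For large $t$ put $\bar p(t)=e(x^{t-t_1})$. By Lemma \ref{levels}(i) and (\ref{consistent}),
$$
|\dot{\bar p}-V_1(\bar p)|+\|J_1(\bar p)-u\|+\ell(\bar p)\le C\e^{-at}.
$$
Start from $p(i_0\tau_1)=\bar p(i_0\tau_1)$ with $i_0$ large. On the successive intervals $[i\tau_1,(i+1)\tau_1]$ solve
$$
\dot p=V_1(p)+\e^{-2\gamma t}\chi(t-i\tau_1)c_i,
$$
where $c_i\in\Sigma$ is chosen as follows. The function $D(t)=\e^{2\gamma t}(p(t)-\bar p(t))$ satisfies
$$
|\dot D-\chi(t-i\tau_1)c_i|\le(\Lip V_1+2\gamma)|D|+C\e^{(2\gamma-a)t}.
$$
If $|D(i\tau_1)|\le1$, choose $c_i$ within $\frac14$ of $-D(i\tau_1)$. Since $a>2\gamma$ and $i_0$ is large, it follows that $|D|\le3$ on the interval and that $|D((i+1)\tau_1)|\le\frac14+\frac3{16}+\frac14\le1$. So the construction continues for ever, and $|p-\bar p|\le3\e^{-2\gamma t}$.

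By Lemma \ref{generator} there is a $\xi(t)$ such that $(p,\xi)$ solves (\ref{coupled}) for $t\ge i_0\tau_1$. Since $\ell_1(p,\xi)\to0$, for large $t$ the curve $y=\Psi(p,\xi,0)$ lies in the unit ball and solves $\dot y=V(y)$. It extends backwards to time $0$ because $V$ is globally Lipschitz. For large $t$ we have $Jy=J_1(p)$, and (ii) follows.

(iii) For large $t$ we can write $y(t)=\Psi(p(t),\xi(t),s(t))$, where $(p,\xi)$ solves (\ref{coupled}) and $\ell_1(p(t),\xi(t))\le C\e^{-\gamma t}$. Given such a $t$, choose a state $x$ with $|p(t)-e(x)|+\lambda(x)\le C\e^{-\gamma t}$. By (\ref{consistent}) and Gronwall's inequality, $|p(t+r)-e(x^r)|\le C\e^{-\gamma t}$ for $0\le r\le1$. Hence $Jy(t+r)$ is within $C\e^{-\gamma t}$ of $h^r(0)=S(r)h(0)$. Comparing with the case $r=0$, and using (H3), gives (iii).
\end{proof}

\begin{corollary}
The conclusions of Theorem \ref{main} hold, in the $H^1$ norm, for the two-dimensional Navier--Stokes equations with any viscosity and any time-independent force in $L^2$. The domain may be smooth and bounded with no-slip boundary conditions, or periodic with velocity and force of zero mean.
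\end{corollary}

\begin{proof}
Write the equations as $\dot u+Au+\mathcal N(u,u)=g$, and let $H$ be the space of divergence-free $H^1$ fields that satisfy the boundary conditions, with norm $\|A^{1/2}u\|_{L^2}$. We have
$$
|(\mathcal N(u,v),w)_{L^2}|\le\|u\|_{L^4}\|\nabla v\|_{L^2}\|w\|_{L^4}\qquad\mbox{and}\qquad\|w\|_{L^4}\le C\|A^{1/4}w\|_{L^2}.
$$
So $A^{-3/4}\mathcal N$ is a bounded bilinear map from $H\times H$ into $H$. Take $\alpha=3/4$ and
$$
f(u)=A^{-3/4}\big(g-\vartheta(\|u\|^2/R^2)\mathcal N(u,u)\big),
$$
where $\vartheta$ is smooth, $0\le\vartheta\le1$, $\vartheta=1$ on $[0,1]$, and $\vartheta=0$ on $[2,\infty)$. This $f$ satisfies our hypotheses.

The usual energy and enstrophy estimates (Temam, 1988, Chapter III) are not affected by the factor $\vartheta$. They give an absorbing ball in $H$ whose radius does not depend on $R$. For large $R$ the two equations therefore agree near their common global attractor, and every Navier--Stokes solution solves the truncated equation from some time on. Backward uniqueness on the attractor is proved in the same chapter.
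\end{proof}

\section{Conclusion and open problems}

By Theorem \ref{main}, the global attractor of a semilinear parabolic equation with backward uniqueness is the global attractor of a Lipschitz ODE, as a topological dynamical system. The ODE also reproduces the asymptotic behaviour of every individual solution. A spectral gap is needed for neither conclusion.

The time $T$ map of $\dot y=V(y)$ is a bi-Lipschitz homeomorphism of $\R^N$ whose global attractor is $A_V$. For the time $T$ maps of parabolic equations this gives the exact realisation conjectured by Robinson \& S\'anchez-Gabites (2013), although not in their dimension $4k+4$. We make no claim about their conjecture for arbitrary homeomorphisms of linear spaces, since our proof uses both smoothing and differentiability. The theorem also applies to attractors that have no log-Lipschitz Ma\~n\'e projection. For these the set $\{(y,Jy):y\in A_V\}\subset\R^N\times H$ is an extension of $\AA$ with a bi-Lipschitz projection, of the kind that Eden et al.\ (2011) ask for.

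The construction has three limitations. First, we have not estimated $N$, and it would be interesting to know whether it can be bounded in terms of the Lyapunov dimension of $\AA$. Second, the vector field is only Lipschitz. The maps $L_{j,k}$ vary by a fixed amount on arbitrarily small scales, so a $C^1$ vector field would need a different embedding. Third, we do not show that the tracking solution in (ii) can be chosen to depend continuously on $u$.

\section{References}

\parindent0pt\parskip3pt

V. Andrieu \& L. Praly (2006) On the existence of a Kazantzis--Kravaris/Luenberger observer. {\it SIAM J. Control Optim.} {\bf 45}, 432--456.

P. Assouad (1983) Plongements lipschitziens dans $\R^n$. {\it Bull. Soc. Math. France} {\bf 111}, 429--448.

A. Bartels, W. L\"uck, \& H. Reich (2008) Equivariant covers for hyperbolic groups. {\it Geom. Topol.} {\bf 12}, 1799--1882.

R.W. Brockett \& D. Liberzon (2000) Quantized feedback stabilization of linear systems. {\it IEEE Trans. Automat. Control} {\bf 45}, 1279--1289.

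A. Eden, C. Foias, B. Nicolaenko, \& R. Temam (1994) {\it Exponential attractors for dissipative evolution equations}. Wiley, New York.

A. Eden, V. Kalantarov, \& S. Zelik (2011) Counterexamples to the regularity of Ma\~n\'e projections and global attractors. arXiv:1108.0217.

M. Efendiev, A. Miranville, \& S. Zelik (2000) Exponential attractors for a nonlinear reaction-diffusion system in $\R^3$. {\it C. R. Acad. Sci. Paris} {\bf 330}, 713--718.

C. Foias, M.S. Jolly, R. Kravchenko, \& E.S. Titi (2012) A determining form for the two-dimensional Navier--Stokes equations: the Fourier modes case. {\it J. Math. Phys.} {\bf 53}, 115623.

C. Foias \& E. Olson (1996) Finite fractal dimension and H\"older--Lipschitz parametrization. {\it Indiana Univ. Math. J.} {\bf 45}, 603--616.

C. Foias, G.R. Sell, \& R. Temam (1988) Inertial manifolds for nonlinear evolutionary equations. {\it J. Diff. Eq.} {\bf 73}, 309--353.

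D. Henry (1981) {\it Geometric theory of semilinear parabolic equations}. Springer, Berlin.

B.R. Hunt \& V.Yu. Kaloshin (1999) Regularity of embeddings of infinite-dimensional fractal sets into finite-dimensional spaces. {\it Nonlinearity} {\bf 12}, 1263--1275.

V. Kalantarov, A. Kostianko, \& S. Zelik (2021) Determining functionals and finite-dimensional reduction for dissipative PDEs revisited. arXiv:2111.04125.

N. Kazantzis \& C. Kravaris (1998) Nonlinear observer design using Lyapunov's auxiliary theorem. {\it Systems Control Lett.} {\bf 34}, 241--247.

A. Kostianko \& S. Zelik (2017) Inertial manifolds for 1D reaction-diffusion-advection systems. Part II: periodic boundary conditions. arXiv:1702.08559.

A. Margaris \& J.C. Robinson (2018) Embedding properties of sets with finite box-counting dimension. arXiv:1811.03872.

J. Milnor (1965) {\it Lectures on the $h$-cobordism theorem}. Princeton University Press, Princeton, NJ.

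J. Nash (1954) $C^1$ isometric imbeddings. {\it Ann. Math.} {\bf 60}, 383--396.

R.S. Palais (1960) Extending diffeomorphisms. {\it Proc. Amer. Math. Soc.} {\bf 11}, 274--277.

E. Pinto de Moura, J.C. Robinson, \& J.J. S\'anchez-Gabites (2011) Embedding of global attractors and their dynamics. {\it Proc. Amer. Math. Soc.} {\bf 139}, 3497--3512.

J.C. Robinson (1999) Global attractors: topology and finite-dimensional dynamics. {\it J. Dynam. Differential Equations} {\bf 11}, 557--581.

J.C. Robinson (2001) {\it Infinite-dimensional dynamical systems}. Cambridge University Press, Cambridge.

J.C. Robinson \& J.J. S\'anchez-Gabites (2013) On finite-dimensional attractors of homeomorphisms. arXiv:1306.5959.

A.V. Romanov (2000) Finite-dimensional limiting dynamics for dissipative parabolic equations. {\it Sb. Math.} {\bf 191}, 415--429.

S. Smale (1967) Differentiable dynamical systems. {\it Bull. Amer. Math. Soc.} {\bf 73}, 747--817.

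T. Tao (2021) Embedding the Heisenberg group into a bounded-dimensional Euclidean space with optimal distortion. {\it Rev. Mat. Iberoam.} {\bf 37}, 1--44.

R. Temam (1988) {\it Infinite-dimensional dynamical systems in mechanics and physics}. Springer, New York.

F.A. Valentine (1945) A Lipschitz condition preserving extension for a vector function. {\it Amer. J. Math.} {\bf 67}, 83--93.

F.W. Wilson (1967) The structure of the level surfaces of a Lyapunov function. {\it J. Diff. Eq.} {\bf 3}, 323--329.

S. Zelik (2013) Inertial manifolds and finite-dimensional reduction for dissipative PDEs. arXiv:1303.4457.

\end{document}
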